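# Mirror Principle for the Full Cohomology of Zero Loci of Vector Bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** The mirror theorem of Lian, Liu and Yau computes the genus zero invariants of a zero locus $X\subset Y$ for classes restricted from $Y$. We give a hypergeometric series that computes them for all classes on $X$. The projective manifold $Y$ is arbitrary. The bundle is a globally generated bundle $G$ twisted by an ample line bundle; it has any rank and need not split. The vanishing cohomology enters through a single extra term, made of special values of the Chern polynomials of the obstruction bundles of $G$. The theorem has one numerical hypothesis, and we show that it is sharp.

**Contents**

1. Introduction
2. Hypergeometric Pairs
3. Applications

## 1. Introduction

### 1.1. The method

Section 2 compares the genus zero theories of a manifold and of a divisor in it. Section 3 applies the comparison to zero loci of vector bundles.

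An Euler class on the stable map space of $Y$ can only be paired with classes that come from $Y$. To reach the other classes of $X$, we proceed in three steps.

1. **(Weights)** Let $D\subset Z$ be a divisor. A curve class $\beta$ gets weight $D\cdot\beta$. A marked point constrained to a cycle in $D$ gets weight $-1$, because it uses up one intersection with $D$.
2. **(Comparison)** In weights $\ge0$ the theory of $Z$ determines that of $D$, and in weights $<0$ the roles are reversed. Both rules are hypergeometric (Theorem 2.4).
3. **(Special values)** The zero locus $X$ is an intersection of linearly equivalent divisors in a projective bundle over $Y$. Iterating step 2 produces special values of a Chern polynomial. A dimension count then handles the negative weights.

### 1.2. Vanishing classes and the main theorem

The formula of Candelas, de la Ossa, Green and Parkes for the quintic [3] was proved by Givental [10] and by Lian–Liu–Yau [19]. Coates and Givental [5] extended it to convex bundles on any projective manifold, with insertions from that manifold. Coates [4] allows one arbitrary insertion.

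More is known for complete intersections in projective space. Beauville [2] and Collino–Jinzenji [6] treated two primitive insertions. Hu [12] treated four, proved reconstruction in several families, and conjectured a general recursion. Argüz, Bousseau, Pandharipande and Zvonkine [1] gave an algorithm in all genera. It factors one of the defining equations, so it needs a split bundle. For hypersurfaces, the recursion of Fan and Lee [7] admits primitive insertions under a degree bound. Our aim is a closed formula for bundles of any rank, split or not.

Let $Y$ be a complex projective manifold of dimension $n+c$, with $n\ge3$. Let $G$ be a globally generated bundle of rank $c\geq 1$, let $A$ be an ample and globally generated line bundle, and put $E=G\otimes A$. Let $i:X\to Y$ be the zero locus of a transverse section of $E$. By Sommese's theorem [18, Theorem 7.1.1] and Hodge theory, $H_2(X)=H_2(Y)$, and there is an orthogonal decomposition
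$$H^*(X)=i^*H^*(Y)\oplus H_{\rm van},\qquad H_{\rm van}=\ker i_*\subset H^n(X).$$
Moreover, the image of $i_*$ contains $H^{\ge n+2c}(Y)$.

Write $e_x(W)=\sum_j x^{\operatorname{rk}W-j}c_j(W)$ for the Chern polynomial. Let $U$ be the bundle on $\overline M_{0,k+1}(Y,\beta)$ with fibers $H^0(C,f^*G(-x_0))$. For $t\in H^{\ge2}(Y)$ put
$$J(x)=\sum_\beta q^\beta J_\beta(x)=z+t+\sum_{\beta,k}\frac{q^\beta}{k!}\,ev_{0*}\Big(\frac{e_x(U)}{z-\psi_0}\prod_{j=1}^k ev_j^*t\cap[\overline M_{0,k+1}(Y,\beta)]^{\rm vir}\Big).$$
These are characteristic numbers of the kind introduced in [19, §3.7]. By [5] they are determined by the invariants of $Y$ and the Chern classes of $G$.

Choose $a\in H^{2(n+c-1)}(Y)$ with $\int_Yc_1(E)\,a=1$. Let $J'(x)=\sum q^\beta J'_\beta(x)$ be the derivative of $J(x)$ with respect to $t$ in the direction
$$P=(-z)^ca-\sum_{A\cdot\beta=1}q^\beta\big[e^{-t/z}(-z)^c\,\partial_aJ_\beta(A-z)\big]_{>0},$$
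where $[\ ]_{>0}$ keeps the positive powers of $z$. If no curve has $A$-degree one, then simply $J'=(-z)^c\partial_aJ$.

Writing $d=A\cdot\beta$, define series $I_0,I_1$ with values in $i^*H^*(Y)$ by
$$
\begin{aligned}
i_*I_0&=\sum_\beta q^\beta\,J_\beta(A+dz)\prod_{l=0}^{d}e_{lz}(E),\\
i_*I_1&=\sum_\beta q^\beta\,J'_\beta(A+(d-2)z)\prod_{l=0}^{d-2}e_{lz}(E).
\end{aligned}\tag{1.1}
$$
Throughout, $\prod_{l=j}^k$ means $\prod_{l\le k}/\prod_{l<j}$. We check in §3.1 that the right sides are push-forwards.

Let $2\kappa$ be the coefficient of $z^0$ in the part of $\int_XI_1(-z)I_1(z)$ with $A\cdot\beta=2$. For $\gamma\in H_{\rm van}$, let $s$ be the power series without constant term that solves
$$s-\kappa s^2=\tfrac12\int_X\gamma^2 .\tag{1.2}$$

**Theorem 1.1.** *Suppose that*
$$2(K_Y+\det E)+(n-2)A\quad\text{is nef.}\tag{$*$}$$
*Then the series*
$$I=I_0+\gamma+sI_1$$
*lies on Givental's cone $\mathcal L_X$. It determines all genus zero descendant invariants of $X$, with arbitrary insertions.*

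If the class in $(*)$ is ample, then $\kappa=0$. The Mirror Conjecture [19, Theorem 1.1] is the case $Y=\mathbf P^4$, $G=\mathcal O$, $A=\mathcal O(5)$, $t=\gamma=0$. For $c\ge3$, condition $(*)$ holds for every $Y$ and $G$ as soon as $A$ is a square. In §3.6 we show that it is sharp.

The proof uses Gathmann's recursion for relative invariants [8], from which he derived the ambient mirror formula in [9]. It also uses the cone techniques of [5], and the projective bundle theorem of Iritani and Koto [15]. The substitution $x=A+dz$ comes from the latter.

## 2. Hypergeometric Pairs

### 2.1. Preliminaries and notations

Coefficients are power series over $\mathbf Q$ in Novikov variables and auxiliary variables. Odd classes carry odd variables, so every insertion is even. The *order* of a monomial $\mu$ is its degree in the auxiliary variables plus the degree of its curve class against a fixed ample class.

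A *series* on a projective manifold $Z$ is a sum $I=\sum\mu I_\mu$, with $I_\mu\in H^*(Z)[z,z^{-1}]$ and constant term $z$. We write $I=[I]_++[I]_-$, where $[I]_+$ is the polynomial part in $z$. For an input $u(\psi)=\sum_{\mu\ne1}\mu u_\mu(\psi)$ with $u_\mu\in H^*(Z)[\psi]$, put
$$\mathsf J_Z(u)=z+u(-z)+\sum_{\beta,k}\frac{q^\beta}{k!}\,ev_{0*}\Big(\frac{\prod_{j=1}^k ev_j^*u(\psi_j)}{z-\psi_0}\cap[\overline M_{0,k+1}(Z,\beta)]^{\rm vir}\Big).$$
The cone $\mathcal L_Z$ is the set of these series. The tangent space $T_I$ at $I\in\mathcal L_Z$ consists of the derivatives of $\mathsf J_Z$ in all directions of input. A tangent vector is determined by its polynomial part. We use the following facts from [5, 11].

- **(T1)** $T_I$ is stable under $z$, it contains $I/z$, and every series in $zT_I$ lies on $\mathcal L_Z$. Exactly one of these series has the form $\mathsf J_Z(\tau)$ with $\tau$ independent of $\psi$.
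- **(T2)** Let $\partial$ be a derivation of the coefficient ring with $\partial q^\beta=(B\cdot\beta)q^\beta$, for a divisor class $B$ (possibly zero). Then $z\partial+B$ preserves $T_I$.
- **(T3)** $\int_ZI(-z)I(z)$ contains only powers $z^k$ with $k\ge2$.

**Definition 2.1.** *The defect $\operatorname{def}(I)$ of a series $I$ is $I$ minus the point of $\mathcal L_Z$ with the same polynomial part.*

The defect has only negative powers of $z$. Its coefficient at $\mu$ is $[I_\mu]_-$ plus an expression in coefficients of lower order.

**Lemma 2.2** (Coates–Givental). *Let $\Phi$ be a polynomial in $z$ and in operators of type (T2). If $I\in\mathcal L_Z$, then $e^{\epsilon\Phi/z}I\in\mathcal L_Z$, where $\epsilon$ is a formal variable.*

*Proof:* Write $e^{\epsilon\Phi/z}I=\tilde I+\Delta$, where $\Delta$ is the defect. By (T1) and (T2),
$$\partial_\epsilon\Delta-\Phi\Delta/z=\Phi\tilde I/z-\partial_\epsilon\tilde I\in T_{\tilde I}.$$
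Since $\Delta$ vanishes at $\epsilon=0$, its lowest coefficient in $\epsilon$ lies in $T_I$. That coefficient has no polynomial part, so it is zero. $\square$

### 2.2. Raising a contact order

Let $i:D\to Z$ be a smooth divisor such that $L=\mathcal O(D)$ is globally generated. For $\alpha\in\mathbf Z_{\ge0}^k$, let $M_\alpha(\beta)\subset\overline M_{0,k}(Z,\beta)$ be Gathmann's space of maps with contact order at least $\alpha_j$ with $D$ at $x_j$. It carries a virtual class, which is the usual one for $\alpha=0$. It is empty if $\sum\alpha_j>L\cdot\beta$, and $ev_j$ maps to $D$ if $\alpha_j>0$. Gathmann's formula [8, Theorem 2.6] is
$$(ev_j^*L+\alpha_j\psi_j)\cap[M_\alpha(\beta)]=[M_{\alpha+e_j}(\beta)]+\sum\frac{m_1\cdots m_p}{p!}\Big[\overline M_{0,|S|+p}(D,\beta_0)\times_{D^p}\prod_{b=1}^pM_{\alpha^{(b)}\cup(m_b)}(\beta_b)\Big].\tag{2.1}$$
The sum is over curves made of an *internal* part mapping to $D$ and $p\ge0$ *tails*, attached with contact orders $m_b\ge1$. The internal part carries a set $S\ni j$ of markings, and
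$$L\cdot\beta_0+\sum_b m_b=\sum_{h\in S}\alpha_h .\tag{2.2}$$
When $\alpha_j=0$, the formula holds on $ev_j^{-1}(D)$, with the refined class $i^![M_\alpha(\beta)]$ on the left.

In [8], $L$ is very ample and the refinement is not stated. The same proof gives both extensions, as follows.

For a hyperplane $H\subset\mathbf P^N$, Section 3 of [8] shows that the right side of (2.1) is the divisor of the $\alpha_j$-th derivative at $x_j$ of the equation of $H$. For $\alpha_j=0$ this is the refined form. An equality of divisors is local in the smooth topology. It therefore holds on the stack $\mathfrak M$ of prestable maps to $\mathbf P^N$, which is covered by stable map spaces with extra markings of order zero.

In general, write $D=\varphi^{-1}(H)$ with $\varphi:Z\to\mathbf P^N$. Composing with $\varphi$, without stabilizing, maps $\overline M_{0,k}(Z,\beta)$ to $\mathfrak M$. The relative obstruction theory is dual to $R\pi_*f^*[T_Z\to\varphi^*T_{\mathbf P^N}]$, and it is perfect because $\mathbf P^N$ is convex. Virtual pull-back [20] defines $[M_\alpha(\beta)]$ and gives (2.1), as in [8, §4]. The boundary terms get the stated classes because, by transversality, this complex restricts on $D$ to $[T_D\to\varphi^*T_H]$. For $L\cdot\beta=0$, the formula is the functoriality theorem of [16].

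### 2.3. The comparison theorem

Give $q^\beta$ the weight $L\cdot\beta$, and give the auxiliary variables arbitrary integer weights. Let $w=w(\mu)$ denote the weight of $\mu$.

**Definition 2.3.** *A series $\mathcal J$ on $Z$ and a series $I$ on $D$ form a hypergeometric pair if*
$$I_\mu=\prod_{l=1}^{w}(L+lz)\;i^*\mathcal J_\mu\quad(w\ge0),\qquad\mathcal J_\mu=\prod_{l=w+1}^{-1}(L+lz)\;i_*I_\mu\quad(w<0).$$

**Theorem 2.4.** *Let $(\mathcal J,I)$ be a hypergeometric pair. Suppose that both defects vanish in all orders below that of $\mu$. Then*
$$
\begin{aligned}
\operatorname{def}(I)_\mu&=\Big[\prod_{l=1}^{w}(L+lz)\;i^*\operatorname{def}(\mathcal J)_\mu\Big]_-&&\text{if }w\ge0,\\
\operatorname{def}(\mathcal J)_\mu&=\Big[\prod_{l=w+1}^{-1}(L+lz)\;i_*\operatorname{def}(I)_\mu\Big]_-&&\text{if }w<0.
\end{aligned}
$$

*Proof:* We construct a pair $(\tilde{\mathcal J},\tilde I)$ lying on the two cones, and compare it with the given pair.

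*Step 1. The generating series.* Take inputs $u_0\in H^*(Z)[\psi]$ and $u_j\in H^*(D)[\psi]$ for $j\ge1$. For now their coefficients are independent variables.

Let $R_m$ be the generating series of $ev_{0*}\big(1/(z-\psi_0)\big)$ over the spaces $M_\alpha(\beta)$ in which $x_0$ has order $m$. Every other marking of order $j$ carries $u_j$, and we divide by the usual factorials. For $m\ge1$ the series takes values in $H^*(D)$; let $\rho_m$ be its coefficient of $z^{-1}$. For $m=0$ it takes values in $H^*(Z)$, and we include the terms $z+u_0(-z)$.

With a new invertible variable $y$, put
$$u(y)=i^*u_0+\sum_{j\ge1}u_jy^{-j}+\sum_{m\ge1}m\rho_my^m,\qquad\Gamma=\sum_m\Gamma_my^m=\mathsf J_D(u(y))\big|_{q^\beta\to q^\beta y^{L\cdot\beta}}.$$
Apply (2.1) at $x_0$. By (2.2), the boundary terms add up to $[\Gamma_m]_-$. Since
$$\frac{L+m\psi}{z-\psi}=\frac{L+mz}{z-\psi}-m,$$
we obtain
$$\Gamma_0=i^*R_0-R_1,\qquad\Gamma_m=(L+mz)R_m-R_{m+1}\quad(m\ge1).\tag{2.3}$$
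Define
$$\tilde{\mathcal J}=R_0+\sum_{m<0}\ \prod_{l=m+1}^{-1}(L+lz)\;i_*\Gamma_m .\tag{2.4}$$

*Step 2. $\tilde{\mathcal J}$ lies on $\mathcal L_Z$.* Fix $j\ge0$ and $\delta\in H^*(D)[\psi]$. Let $N=\sum N_my^m\in T_\Gamma$ be the tangent vector with polynomial part $y^{-j}\delta(-z)$. Let $v=\sum v_my^m$ be its coefficient of $z^{-1}$. Write $\partial_j(\delta)$ for the derivative with respect to $u_j$ in the direction $\delta$, and put
$$\mathcal D=\partial_{j+1}(\delta)-\partial_j\big((L+j\psi)\delta\big)+\sum_{p\ge1}p\,\partial_p(v_{-p}).$$
For $j=0$ the middle term means $\partial_0(i_*\delta)$.

Add to the spaces defining $R_m$ a marking of order $j$ carrying $\delta$, and apply (2.1) at that marking. The boundary terms are of two kinds.

- If $x_0$ is internal, they add up to $[N_m]_-$, pushed forward to $Z$ when $m=0$.
- If $x_0$ lies on a tail of contact order $p$, the rest of the curve contributes the insertion $p\,v_{-p}$ at the node. These terms add up to $\sum p\,\partial_p(v_{-p})R_m$.

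Hence
$$\mathcal DR_0=-i_*N_0,\qquad\mathcal D\rho_m=-v_m\quad(m\ge1).$$
It follows that
$$[\mathcal D\Gamma]_+=\big(y^{-1}-L+jz\big)y^{-j}\delta(-z)-y\partial_yv=\big[(y^{-1}-L-zy\partial_y)N\big]_+ .$$
Both $\mathcal D\Gamma$ and $(y^{-1}-L-zy\partial_y)N$ lie in $T_\Gamma$, the second by (T2). So they are equal:
$$\mathcal D\Gamma_m=N_{m+1}-(L+mz)N_m .$$
When $\mathcal D$ is applied to (2.4), the sum telescopes to $i_*N_0$. Thus $\mathcal D\tilde{\mathcal J}=0$, and so $\mathcal D\operatorname{def}(\tilde{\mathcal J})=0$.

Let $\Theta$ be the part of lowest order of this defect. Since $v$ has positive order,
$$\partial_{j+1}(\delta)\Theta=\partial_j\big((L+j\psi)\delta\big)\Theta\qquad\text{for all }j,\delta .$$
So every derivative of $\Theta$ in $u_1,u_2,\dots$ equals a derivative in $u_0$. When $u_1=u_2=\dots=0$, the series $\Gamma$ has no negative powers of $y$, so $\tilde{\mathcal J}=\mathsf J_Z(u_0)$ and $\Theta=0$. Induction on the degree in $u_1,u_2,\dots$ gives $\Theta=0$.

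*Step 3. The partner.* Now specialize the inputs, so that $u_0$ contains only monomials of weight $\ge0$, and $u_j$ for $j\geq 1$ only monomials of weight $-j$. Then $R_m$ contains only monomials of weight $\ge m$. The same is therefore true of $\Gamma_m$. Define
$$\tilde I_\mu=\sum_{m\le w}\ \prod_{l=m+1}^{w}(L+lz)\;\Gamma_{m,\mu}.$$
For $w\ge0$, the terms with $m\ge0$ telescope by (2.3) to $\prod_{l=1}^w(L+lz)\,i^*R_{0,\mu}$. Using $i^*i_*=L$ and (2.4), we see that $(\tilde{\mathcal J},\tilde I)$ is a hypergeometric pair.

Substitute $\mu\mapsto(\zeta\eta)^{w}\mu$ and $y=\eta^{-1}$ in $\Gamma$. By the divisor equation, with $\log\zeta$ as a formal variable, the series
$$\hat\Gamma=\sum_{\mu,m}\mu\,\Gamma_{m,\mu}\,\zeta^{w+L/z}\eta^{w-m}$$
lies on $\mathcal L_D$. By Lemma 2.2, so does $e^{\epsilon z\partial_\zeta\partial_\eta}\hat\Gamma$. Each coefficient is polynomial in $\eta$ and $\epsilon$, so we may put $\epsilon=1$, $\zeta=1$, $\eta=0$. The result is $\tilde I$. Hence $\tilde I\in\mathcal L_D$.

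*Step 4. Comparison.* Up to terms involving inputs of lower order, $\tilde{\mathcal J}_\mu$ equals $u_{0,\mu}(-z)$ if $w\ge0$, and $\tilde I_\mu$ equals $u_{-w,\mu}(-z)$ if $w<0$. We can therefore choose the inputs recursively so that $[\tilde{\mathcal J}]_+=[\mathcal J]_+$ in weights $\ge0$ and $[\tilde I]_+=[I]_+$ in weights $<0$.

By induction on the order, the two pairs then agree below the order of $\mu$. At $\mu$ we have $\mathcal J_\mu-\tilde{\mathcal J}_\mu=\operatorname{def}(\mathcal J)_\mu$ if $w\ge0$, and $I_\mu-\tilde I_\mu=\operatorname{def}(I)_\mu$ if $w<0$. Apply Definition 2.3 to both pairs, subtract, and take negative parts. $\square$

**Corollary 2.5.** *Let $X=Z_0\subset Z_1\subset\dots\subset Z_r=Z$, where each $Z_k$ is a smooth divisor of class $L$ in the next, and let $\iota:X\to Z$ be the inclusion. Let $\mathcal J\in\mathcal L_Z$, and let $I$ be a series on $X$ with*
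$$I_\mu=\prod_{l=1}^{w}(L+lz)^r\,\iota^*\mathcal J_\mu\quad(w\ge0),\qquad\mathcal J_\mu=\prod_{l=w+1}^{-1}(L+lz)^r\,\iota_*I_\mu\quad(w<0).\tag{2.5}$$
*If $I\notin\mathcal L_X$, then $\operatorname{def}(I)$ has a nonzero term $\mu\Delta$ of lowest order with $w(\mu)<0$. If $w(\mu)=-1$, then $\iota_*\Delta=0$.*

*Proof:* Define a series on each $Z_k$ by the rules of Definition 2.3. In weights $\ge0$ descend from $\mathcal J$, and in weights $<0$ ascend from $I$. By (2.5), consecutive series form hypergeometric pairs.

Take $\mu$ of lowest order at which one of the defects is nonzero. If $w(\mu)\ge0$, Theorem 2.4 and $\operatorname{def}(\mathcal J)=0$ show that all defects vanish at $\mu$, a contradiction. So $w(\mu)<0$. The second formula of Theorem 2.4 now gives $\operatorname{def}(I)_\mu\ne0$, and also the last assertion. $\square$

## 3. Applications

We return to the notation of §1.2, and assume $(*)$ through §3.4.

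### 3.1. Degrees

Give $z$ and $x$ degree $1$, and a class in $H^p$ degree $p/2$. Give the coordinate of $t$ or $\gamma$ dual to such a class degree $1-p/2$. The coordinates of $t$ then have degree $\le0$. Condition $(*)$ says that
$$c_1(X)\cdot\beta\le\tfrac{n-2}{2}\,A\cdot\beta\tag{3.1}$$
for all effective $\beta$. By the dimension formula,
$$\deg J_\beta=1-(c_1(X)+cA)\cdot\beta,\qquad\deg J'_\beta=n+2c-1-(c_1(X)+cA)\cdot\beta .$$

Every term of (1.1) is divisible by $e_0(E)=i_*1$, except the terms of $I_1$ with $d\le1$. The term with $d=0$ is
$$\frac{(-z)^c\,a\,e^{t/z}}{e_{-z}(E)}=e^{t/z}\Big(a+\frac{[pt]}z\Big).\tag{3.2}$$
A term with $d=1$ has no positive powers of $z$, by the choice of $P$. By (3.1), its degree is at least $c+n/2$. So in both cases the coefficients lie in $H^{\ge n+2c}(Y)$, and $I_1$ is well defined.

### 3.2. The zero locus as a complete intersection

Choose an exact sequence
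$$0\to V\to\mathcal O^r\to G\to0,\qquad r>c .$$
Thus $e_x(V)e_x(G)=x^r$. The images of the sections $g\in H^0(A)^{\oplus r}$ generate $E$. By deformation invariance, we may assume that $X$ is cut out by the image of a general $g$.

Let $Z=\mathbf P(V\oplus A^{-1})$ be the bundle of lines. Then $\mathcal O_Z(1)$ is globally generated; call its class $\xi$. There are tautological sections $v$ of $V(1)$ and $v_0$ of $A^{-1}(1)$. The section $v+v_0g$ of $\mathcal O_Z(1)^{\oplus r}$ can vanish only where $v_0\ne0$, that is, on the total space of $V\otimes A$. There it vanishes transversally along the graph of $-g$ over $X$.

This defines an embedding $\iota:X\to Z$. After a general linear change of the $r$ equations, Bertini's theorem gives a chain $Z_0\subset\dots\subset Z_r$ as in Corollary 2.5.

The zero section $Y\subset Z$ has class $e_\xi(V)$, and $\iota$ is homotopic to the inclusion through $Y$. Hence
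$$\iota^*\xi=A,\qquad(\xi-A)\,e_\xi(V)=0,\qquad\iota_*b=e_\xi(V)\,i_*b\quad\text{for }b\in H^*(X).\tag{3.3}$$

### 3.3. A point on the cone of $Z$

Let $W$ be a bundle on $Y$ with globally generated dual. Let $\mathcal L_W$ be the cone of its total space, equivariant for the scaling action with parameter $x$, with inputs polynomial in $x$. We use three known results.

- **(a)** The shift operator $\mathcal Sf(x)=e_x(W)f(x-z)$ preserves the tangent space at $\mathsf J_W(t)$, for $t\in H^*(Y)$ [14, 15].
- **(b)** Multiplying the coefficient of $q^\beta$ by $\prod_{l=0}^{A\cdot\beta-1}(x-A-lz)$ maps $\mathcal L_W$ into $\mathcal L_{W\oplus A^{-1}}$. This is the hypergeometric modification of [5]. Its proof, by quantum Riemann–Roch and Lemma 2.2, applies to any point of the cone.
- **(c)** If $\operatorname{rk}W\ge2$ and $f(x)\in\mathcal L_W$, then
$$\sum_{k\ge0}\frac{Q^k\,f(\xi+kz)}{\prod_{l=1}^ke_{\xi+lz}(W)}\in\mathcal L_{\mathbf P(W)},$$
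where $Q$ records the degree against $\xi$ [15, 17]. In [15] this is stated for $f=\mathsf J_W(t)$. The transform turns $x$ into $\xi+zQ\partial_Q$, so the general case follows from Lemma 2.2 and (T1).

Since $V=\mathcal O^r-G$ in $K$-theory, $\mathsf J_V(t)=J(x)$. Since $P$ is divisible by $z$, the series $J'$ lies in $zT_J$. By (a) and (T1), $J+s\,\mathcal S^2J'\in\mathcal L_V$ for a formal variable $s$. Applying (b) and (c), we find that
$$\mathcal J=\sum_{\beta,\;k\ge0}\frac{q^\beta Q^k}{\prod_{l=1}^{k-A\cdot\beta}(\xi-A+lz)}\left(\frac{J_\beta(\xi+kz)}{\prod_{l=1}^ke_{\xi+lz}(V)}+s\,\frac{J'_\beta(\xi+(k-2)z)}{\prod_{l=1}^{k-2}e_{\xi+lz}(V)}\right)$$
lies on $\mathcal L_Z$.

### 3.4. Proof of Theorem 1.1

Inside $Z$, the Novikov monomials of $X$ are $\bar q^\beta=q^\beta Q^{A\cdot\beta}$. Give $q^\beta Q^k$ weight $k$, the coordinates of $t$ weight $0$, and those of $\gamma$ weight $-1$. Substitute for $s$ the solution of (1.2), written in $\bar q$. It has weight $-2$.

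Let $\hat I$ be the series on $X$ whose component in $H_{\rm van}$ is $\gamma$, and whose push-forward is
$$i_*\hat I=\sum_{\beta,\;j\ge0}\frac{\bar q^\beta Q^j}{j!\,z^j}\left(J_\beta(A+kz)\prod_{l=0}^ke_{lz}(E)+s\,J'_\beta(A+(k-2)z)\prod_{l=0}^{k-2}e_{lz}(E)\right),\qquad k=A\cdot\beta+j .$$
The only new term not visibly divisible by $e_0(E)$ has $\beta=0$ and $j=1$. It is a multiple of $a$, so it is a push-forward. Setting $Q=0$ with $\bar q$ fixed turns $\hat I$ into $I$. It therefore suffices to show that $\hat I\in\mathcal L_X$.

The pair $(\mathcal J,\hat I)$ satisfies (2.5) with $L=\xi$. For $j=k-A\cdot\beta\ge0$, this follows from (3.3), from $\iota_*\gamma=0$, and from
$$e_{A+lz}(V)\,e_{lz}(E)=(A+lz)^r .$$
For $j<0$, the term of $\mathcal J$ contains the factor $\xi-A$, so it restricts to zero on $X$. If its weight is negative, it also contains $e_\xi(V)$, and then it vanishes on $Z$.

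Put $\deg\bar q^\beta=c_1(X)\cdot\beta$ and $\deg Q=1-c$. By §3.1, the coefficient of $s$ in $\hat I$ has degree $n-1$. So $\deg\kappa=n-2$, $\deg s=2-n$, and $\hat I$ is homogeneous of degree $1$. By the dimension formula, so is its defect. Both involve only monomials in $\bar q,Q,t,\gamma$. By (3.1), every such monomial satisfies
$$\deg\mu\le\tfrac{n-2}2\,w(\mu),\tag{3.4}$$
and the inequality is strict if $\mu$ contains $Q$.

Suppose that $\hat I\notin\mathcal L_X$, and take $\mu\Delta$ as in Corollary 2.5, with $w=w(\mu)<0$. The class $\Delta$ has degree $1-\deg\mu$ and only negative powers of $z$. By (3.4), its cohomological components have complex degree at least
$$2+\tfrac{n-2}{2}\,|w| .$$

If $w=-1$, this exceeds $n/2$. In these degrees $i_*$, and hence $\iota_*$, is injective. So $\iota_*\Delta=0$ gives $\Delta=0$.

If $w\le-3$, it exceeds $n$, so again $\Delta=0$.

If $w=-2$, then $\Delta=b\,[pt]/z$ for a scalar $b$. Consider the coefficient of $z^0$ in the weight $-2$ part of $\int_X\hat I(-z)\hat I(z)$. This pairing has degree $2-n$, so by (3.4) no monomial containing $Q$ contributes. By (3.2) and (1.2), the coefficient equals
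$$\int_X\gamma^2-2s+2\kappa s^2=0 .$$
Passing from $\hat I$ to the cone point $\hat I-\operatorname{def}(\hat I)$ changes the coefficient of $\mu z^0$ by $2b$. By (T3), $b=0$.

Each case contradicts $\Delta\ne0$. Hence $I\in\mathcal L_X$. If the class in $(*)$ is ample, then (3.4) is strict whenever $\beta\ne0$, and so $\kappa=0$.

It remains to recover the invariants. Multiplication by $e^{t'/z}$, with $t'\in H^{\le1}(X)$, preserves the cone. This is the string equation, together with the fact that the Albanese map contracts rational curves. At the origin, the derivatives of $e^{t'/z}I$ in $t',t,\gamma$ span $H^*(X)$. So these derivatives span the tangent space.

By (T1), the unique tangent vector of the form $1+O(1/z)$ is $\mathsf J_X(\tau)/z$. The map $(t',t,\gamma)\mapsto\tau$ is a formal submersion onto $H^*(X)$. We thus obtain $\mathsf J_X(\tau)$ for all $\tau$, and by (T1) the whole cone. $\square$

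### 3.5. First examples

*Example 1: the quintic.* Take $Y=\mathbf P^4$, $G=\mathcal O$, $A=\mathcal O(5)$ and $t=\gamma=0$. Then
$$I=z\sum_{d\geq 0}q^d\,\frac{\prod_{l=1}^{5d}(5H+lz)}{\prod_{l=1}^d(H+lz)^5}=f_0z+g_1H+O(1/z).$$
By (T1), $I/f_0=\mathsf J_X(g_1H/f_0)$. This is the identity from which [19, §3.1] deduces the Mirror Conjecture.

*Example 2: a check.* Take a cubic of dimension $n\ge4$, with $G=\mathcal O$, $A=\mathcal O(3)$ and $t=0$. Then $I=\mathsf J_X(\tau)$ with
$$\tau=\gamma+s\big(H^{n-1}/9-q/3\big).$$
The vanishing component of $I$ is exactly $\gamma$, so the genus zero potential $F$ satisfies $\partial_sF(\tau)=0$. Using the known value $\langle\gamma,\gamma,H^{n-1}\rangle_1=-6\int\gamma^2$, we get
$$\partial_s^2F(0)=q/3+6q/9=q .$$
This agrees with Hu's computation [12], where associativity alone leaves the two possibilities $q$ and $4q$.

*Example 3: general bundles.* Let $A=B^e$ with $B$ ample and globally generated. By Mori's theorem, $K_Y+(n+c+1)B$ is nef. So $(*)$ holds whenever
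$$e(n-2+2c)\ge2(n+c+1).$$
This covers every $Y$ and every globally generated $G$ when $e=2$ and $c\ge3$, when $e=3$ and $c\ge2$, and when $e\ge4$. In particular it covers these twists of all globally generated homogeneous bundles on flag manifolds.

### 3.6. The hypothesis is sharp

**Theorem 3.1.** *Put $\Lambda=2(K_Y+\det E)+(n-1)A$.*

*(i) If $\Lambda$ is ample and $(n,c)\ne(3,1)$, then $(*)$ holds, and hence so does Theorem 1.1.*

*(ii) For every even $n\ge4$ there is an example with $\Lambda=0$ whose potential is not a function of the ambient variables and $\int\gamma^2$. No formula of the shape of Theorem 1.1 holds for it.*

*Proof:* (i) Suppose that $(*)$ fails. By the cone theorem, it fails on a rational curve $C$ with $-K_Y\cdot C\le n+c+1$. Put $e=A\cdot C$ and $\rho=-(K_Y+\det E)\cdot C$. Then
$$(n-2)e<2\rho<(n-1)e,\qquad\rho\le n+c+1-ce .$$
The first pair of inequalities has no integer solution with $e\le2$. So $e\geq 3$, and $3(n-2+2c)<2(n+c+1)$. This says $n+4c<8$, which forces $(n,c)=(3,1)$.

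(ii) Take $Y=\mathbf P^{n+2}$, $G=\mathcal O^2$ and $A=\mathcal O(2)$. Then $\Lambda=0$ and $\dim H_{\rm van}=n+3$. Suppose that the potential depends on $\gamma$ only through $\int\gamma^2$. At any point, choose a nonzero complex class $\delta\in H_{\rm van}$ with $\int\delta^2=\int\delta\gamma=0$. All third derivatives $\partial_\delta^2\partial_bF$ vanish there, so $\delta*\delta=0$. But the big quantum cohomology of this variety is generically semisimple [13]. $\square$

### 3.7. Concluding remarks

The Mirror Principle of [19] concerns arbitrary multiplicative classes, and concave bundles as well as convex ones. By [5], the theory of $X$ twisted by any bundle and any invertible multiplicative class is an explicit linear transform of $\mathcal L_X$. Theorem 1.1 therefore determines all such characteristic numbers on the genus zero stable map spaces of $X$, with arbitrary insertions.

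Theorem 2.4 needs neither ampleness nor a numerical hypothesis, but the closed formula needs both. Without them, the terms of negative weight are no longer controlled by dimension, and we do not have a formula for those terms.
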